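\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ox}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\bn}{\boldsymbol{\nu}}

\begin{document}

\title[The $E_2$-term of the May spectral sequence]{The $E_2$-term of the May spectral sequence at the prime two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 55T15; Secondary 55S10, 20G10}

\begin{abstract}
The May spectral sequence computes the cohomology of the Steenrod algebra from that of its associated graded algebra. At the prime two, May conjectured in 1964 that the $E_2$-term is generated by the elements $b_{ij}$ and $h_i(S)$, and Lin later conjectured that it has no nonzero nilpotent element. Both statements were known in a finite range. We prove them in all degrees, and we give an additive basis of the $E_2$-term. The proof adjoins the generators of the May complex one row at a time and carries Frobenius twists through this induction. As an application, we identify the $E_2$-term with an explicit ring of functions on the triangular matrices of square zero.
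\end{abstract}

\maketitle

\section{Introduction}

Let $k=\mathbb Z/2$, and let $A$ be the mod two Steenrod algebra. Its cohomology $\Ext_A(k,k)$ is the $E_2$-term of the Adams spectral sequence for the stable homotopy groups of spheres. In order to compute it, J.~P.~May \cite{may:thesis}, \cite{may} filtered $A$ by the powers of its augmentation ideal and obtained a spectral sequence
$$
E_2=\Ext_{E^0A}(k,k)\Longrightarrow \Ext_A(k,k).
$$
It is the standard tool for computing $\Ext_A(k,k)$ by hand ({\it cf.}\ \cite{tangora}, \cite{r:book}). May showed that $E_2$ is the cohomology $HX$ of the commutative differential algebra
\begin{equation}\label{X}
X=k[R_{ij}:0\le i<j],\qquad dR_{ij}=\sum_{i<l<j}R_{il}R_{lj}.
\end{equation}
The generator $R_{ij}$ is written $h_{j-i,i}$ in \cite{r:book}. It has cohomological degree $s=1$, internal degree $t=2^j-2^i$ and May weight $w=j-i$. Let $X_n$ be the subalgebra generated by the $R_{ij}$ with $j\le n$. It is a direct summand of the complex $X$, and $HX=\bigcup_nHX_n$. The algebra $HX_n$ is also the cohomology of the first Frobenius kernel of the group of unitriangular matrices of size $n+1$ in characteristic two.

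We recall the known cycles. The squares give the classes
$$
b_{ij}=[R_{ij}^2].
$$
Put $R_{ij}=0$ for $i\ge j$. For finite sets $S$ and $T$ of equal size, let $R_{S,T}$ be the minor of the matrix $(R_{ij})$ with rows $S$ and columns $T$. The expansion of a bordered determinant shows
\begin{equation}\label{dminor}
dR_{S,T}=\sum_{l\notin S\cup T}R_{S\cup\{l\},T\cup\{l\}}.
\end{equation}
We call $(S,T)$ a {\it Dyck pair} if $S$ and $T$ are disjoint, $S\cup T$ is a nonempty interval, and each proper nonempty initial segment of this interval contains more elements of $S$ than of $T$. In this case every term of \eqref{dminor} has a zero row or a zero column, and we obtain a class
$$
h_{S,T}=[R_{S,T}].
$$
These are the elements $h_i(S)$ of May, written in the determinantal form of W.~Lin \cite{lin}. For example, $h_i=h_{\{i\},\{i+1\}}$, and the Massey product $h_0(1)\in\langle h_1,h_0,h_1,h_2\rangle$ is $h_{\{0,1\},\{2,3\}}$. Note that $b_{i,i+1}=h_i^2$.

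May conjectured in \cite{may:thesis} that these classes generate $HX$. Lin conjectured in \cite{lin} that $HX$ has no nonzero nilpotent element. To our knowledge, the results on these questions are the following:
\begin{itemize}
\item $HX$ was determined in a range of stems by May \cite{may:thesis} (see also Tangora \cite{tangora}).
\item Both conjectures were proved for $HX_n$ with $n\le7$ by Lin \cite{lin}, who also gave the relations in that range.
\item For every $n$, the ring $HX_n$ is known up to nilpotent elements and $2$-power roots, by Suslin, Friedlander and Bendel \cite{sfb}.
\end{itemize}
The computations of the cohomology of Frobenius kernels by Andersen and Jantzen \cite{aj} and by Friedlander and Parshall \cite{fp} are mainly for primes larger than the size of the matrices, and they do not cover our case. We prove both conjectures.

\begin{theorem}\label{main}
The classes $b_{ij}$ for $j-i\ge2$ and $h_{S,T}$ for Dyck pairs $(S,T)$ form a minimal set of generators of the algebra $HX$.
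\end{theorem}

\begin{theorem}\label{red}
The algebra $HX$ has no nonzero nilpotent element.
\end{theorem}

To state the additive structure, we need some notation. For a partition $\la$, let $|\la|$ be its size and $\la'_c$ the length of its $c$th column. For two partitions $\la$ and $\nu$, put
$$
m_i(\la,\nu)=\#\{c:\la'_c=\nu'_c=i\}\qquad(i\ge1).
$$
We call $(\la,\nu)$ {\it admissible} if $|\la'_c-\nu'_c|\le1$ for all $c$ and every $m_i(\la,\nu)$ is even. A sequence $\bn=(\nu^0,\dots,\nu^n)$ of partitions is {\it admissible} if $(\nu^{l-1},\nu^l)$ is so for $0\le l\le n$, where $\nu^{-1}=\emptyset$. For such a sequence, put
\begin{equation}\label{ST}
S_c=\{l:(\nu^l)'_c>(\nu^{l-1})'_c\}\quad\text{and}\quad T_c=\{l:(\nu^l)'_c<(\nu^{l-1})'_c\}.
\end{equation}
Thus the length of the $c$th column traces a path, which goes up at $S_c$ and down at $T_c$. Each horizontal step at a positive height is taken by an even number of these paths.

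\begin{theorem}\label{basis}
The module $HX_n$ has a basis indexed by the admissible sequences $(\nu^0,\dots,\nu^n)$ with $\nu^n=\emptyset$. The basis element for such a sequence has
$$
s=\sum_c\#S_c,\qquad t=\sum_l2^l|\nu^l|\qquad\text{and}\qquad w=\sum_l|\nu^l|.
$$
Moreover, $HX$ vanishes when $w-s$ is odd.
\end{theorem}

For example, $b_{02}$ corresponds to $((2),(2),\emptyset)$, and $h_0(1)$ to $((1),(1,1),(1),\emptyset)$. The relation $h_0h_1=0$ reflects the fact that $((1),(1),\emptyset)$ is not admissible.

Our proof loosely resembles the computation of a Bockstein spectral sequence by Kato and Shimomura \cite{ks}. They commute the Frobenius operation $P^0$ with the connecting homomorphisms to obtain whole families from a few classes, and treat the remaining classes by Massey products. Here the inductive step is a functor $\Phi$ which adjoins one row of the matrix $(R_{ij})$. It commutes with Frobenius twists (see \eqref{commute}), and this reduces every class, modulo multiples of squares, to products of the $h_{S,T}$. The connecting homomorphisms that arise all vanish by parity.

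As an application, we determine the multiplication of $HX$ in section 6. Let $\mathcal O_n$ be the reduced coordinate ring of the variety of strictly upper triangular matrices $R=(R_{ij})_{0\le i,j\le n}$ with $R^2=0$.

\begin{theorem}\label{ring}
Restriction of cycles to this variety maps $HX_n$ isomorphically onto the subalgebra of $\mathcal O_n$ generated by the squares $R_{ij}^2$ and the minors $R_{S,T}$ of Dyck pairs.
\end{theorem}

Thus a polynomial in the $b_{ij}$ and the $h_{S,T}$ is zero in the $E_2$-term if and only if it vanishes on all strictly upper triangular matrices of square zero over the algebraic closure of $k$. Lin also proposes in \cite{lin} an explicit list of defining relations. We do not prove that this list is complete.

\section{Even complexes of polynomial functors}

By a {\it functor} we mean a direct sum of homogeneous strict polynomial functors over $k$ \cite{fs}. A homogeneous functor of polynomial degree $m$ amounts to a polynomial representation of degree $m$ of the group scheme $GL(V)$, where $V$ has a basis $v_1,\dots,v_N$ with $N\ge m$. We always take $N$ large enough.

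Let $\De_\la$ and $\nabla_\la$ be the Weyl functor and the Schur functor of highest weight $\la$, so that $\nabla_{(r)}=\Sym^r$ and $\nabla_{(1^r)}=\La^r$. A functor is {\it good} if it has a filtration whose quotients are Schur functors. We write
$$
F^\la=\Hom(\De_\la,F)
$$
for the space of highest weight vectors of weight $\la$ in $F(V)$. We order weights first by size and then lexicographically. This order is compatible with addition. Let $F_{\le\la}$ be the largest subfunctor of $F$ whose weights are all $\le\la$, and define $F_{<\la}$ likewise. We use the following standard facts.

\begin{itemize}
\item[(a)] If $F$ is good, then $\Ext^i(\De_\la,F)=0$ for $i>0$, and there is a natural isomorphism $F_{\le\la}/F_{<\la}\cong F^\la\ox\nabla_\la$ \cite[II.4]{j}.
\item[(b)] Injective functors are good, and the global dimension is finite in each polynomial degree. If $F$ and $G$ are good, so are $F\ox G$ and $F(k\oplus-)$ \cite[II.4 and II.A]{j}.
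\item[(c)] $\Sym(U\ox-)^\la\cong\nabla_\la(U)$ naturally in $U$. This follows from the Cauchy filtration \cite[III.1]{abw}.
\item[(d)] For any $F$, the space $(\nabla_\la\ox F)^\nu$ is naturally isomorphic to the space of vectors of weight $\nu-\la$ in $F(V)$ which are killed by $E_{i,i+1}^{(a)}$ for all $i$ and all $a>\la_i-\la_{i+1}$. Here $E_{i,i+1}^{(a)}$ is the $a$th divided power of the raising operator $v_{i+1}\mapsto v_i$. Indeed, both spaces are $\Hom(\De_{\nu/\la},F)$, by \cite{ku} and by the presentation of the skew Weyl functor $\De_{\nu/\la}$ in \cite[II.3]{abw}.
\end{itemize}

For a complex $F$ of functors, consider the hyper-Ext group
$$
M_\nu(F)=\Ext^*(\De_\nu,F).
$$
It is the cohomology of $F^\nu$ if the terms of $F$ are good, and $M_\emptyset(F)=H(F(0))$ in any case. Put
$$
\ep(\nu)=\sum_c\binom{\nu'_c}2=\sum_i(i-1)\nu_i.
$$
We call $F$ {\it even} if $M_\nu(F)$ is concentrated in degrees congruent to $\ep(\nu)$ mod $2$ for every $\nu$. Parity conditions of this kind go back to Cline, Parshall and Scott \cite{cps}.

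We now define the inductive step. For a functor $F$, put
\begin{equation}\label{Phi}
\Phi F(V)=F(kv_0\oplus V)\ox\Sym(V),\qquad e=\sum_{b\ge1}E_{0b}\ox v_b.
\end{equation}
Here $E_{0b}$ is the matrix unit which sends $v_b$ to $v_0$. It acts on $F(kv_0\oplus V)$ as an element of the Lie algebra, while $v_b$ acts on $\Sym(V)$ by multiplication. The operators $E_{0b}$ commute and have square zero, so $e^2=0$. The map $e$ is $GL(V)$-equivariant. We place $x\ox y$ in degree $-g$ if $x\in F(kv_0\oplus V)$ has polynomial degree $g$ in $V$. Then $\Phi F$ is a complex of functors. We extend $\Phi$ to complexes by taking total complexes. It is exact, it preserves quasi-isomorphisms, and by (b) it preserves complexes with good terms.

Let $L_{-1}=k$ be the constant functor, and put $L_n=\Phi L_{n-1}$. If $U_n$ denotes a space with basis $u_0,\dots,u_n$, induction on $n$ gives
$$
L_n(V)=X_n\ox\Sym(U_n\ox V).
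$$
Indeed, at the $n$th step we rename $u_i\ox v_0$ as $R_{in}$, and the new factor $\Sym(V)$ as $\Sym(u_n\ox V)$. Writing $R_{i,n+b}=u_i\ox v_b$, we see that the differential of $L_n$ is the derivation
\begin{equation}\label{dL}
dR_{ij}=\sum_{i<l<j,\ l\le n}R_{il}R_{lj}.
\end{equation}
In particular, $L_n(0)=X_n$, where the degree of the complex is $s-w$. Hence
\begin{equation}\label{M0}
M_\emptyset(L_n)=HX_n.
\end{equation}

Let $\La^{r(1)}$ denote the Frobenius twist of $\La^r$. All our computations rest on the following lemma.

\begin{lemma}\label{key}
Let $\Psi$ be either $\Phi$ or $\La^{r(1)}\ox-$, and let $F$ be an even complex.
\begin{enumerate}
\item The complex $\Psi F$ is even. The module $M_\nu(\Psi F)$ has an increasing filtration indexed by the partitions $\la$, natural for maps of even complexes, with quotients
$$
M_\la(F)\ox M_\nu(\Psi\nabla_\la).
$$
\item Let $f\colon F'\to F$ be a map of even complexes, and suppose that $M_\la(F)=C_\la+\operatorname{Im}M_\la(f)$ for subspaces $C_\la$. Then $M_\nu(\Psi F)$ is spanned by $\operatorname{Im}M_\nu(\Psi f)$ together with any classes whose leading terms span the spaces $C_\la\ox M_\nu(\Psi\nabla_\la)$. In particular, if all $M_\la(f)$ are onto, so are all $M_\nu(\Psi f)$.
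\end{enumerate}
\end{lemma}

\begin{proof}
Lemmas \ref{step} and \ref{twist}, which are proved below by direct computation, show that $M_\nu(\Psi\nabla_\la)$ lies in degrees congruent to $\ep(\la)+\ep(\nu)$. By (b), we may replace $F$ by a complex with good terms, and a map by a map of such complexes. By (a), the subcomplexes $\Psi(F_{\le\la})$ filter $\Psi F$ with quotients $F^\la\ox\Psi\nabla_\la$. The value of $M_\nu$ on this quotient is $M_\la(F)\ox M_\nu(\Psi\nabla_\la)$, which lies in degrees congruent to $\ep(\nu)$ for every $\la$. Therefore all connecting homomorphisms vanish, and (1) follows.

The map induced by $M_\nu(\Psi f)$ on the quotient for $\la$ is $M_\la(f)\ox1$. This gives (2) by induction on $\la$.
\end{proof}

We deduce the first three theorems from this lemma and the lemmas of sections 3 and 5.

\begin{proof}[Proof of Theorem \ref{basis}]
The complex $L_{-1}$ is even, and so is every $L_n$ by Lemma \ref{key}. With \eqref{M0}, this gives the last assertion. By Lemma \ref{step}, $M_\nu(\Phi\nabla_\la)$ has dimension one if $(\la,\nu)$ is admissible and is zero otherwise. Hence, by induction on $n$, $M_\nu(L_n)$ has a basis indexed by the admissible sequences ending in $\nu$.

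In the basis element for $\bn$, the number of factors $R_{ij}$ with $i\le l<j$ is the polynomial degree $|\nu^l|$. By Lemma \ref{step}, the number of factors $R_{lj}$ in the $l$th row is the number of $c$ with $l\in S_c$. The formulae for $s$, $t$ and $w$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Squaring is a linear map $M_\nu(L_n)\to M_{2\nu}(L_n)$. We show that it is injective by induction on $n$, the case $n=-1$ being clear. Suppose that a nonzero class has leading term $x\ox\gamma_{\la\nu}$, where $\gamma_{\la\nu}$ is the generator in Lemma \ref{step}. By Lemma \ref{mult}, its square lies in filtration $2\la$ and maps to $x^2\ox\gamma_{\la\nu}^2=x^2\ox\gamma_{2\la,2\nu}$ in the quotient. This is nonzero by the inductive hypothesis. Now take $\nu=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The classes generate $HX$ by Corollary \ref{module}. They are nonzero, since every monomial of a boundary is divisible by some $R_{il}R_{lj}$, and no monomial of the nonzero polynomials $R_{ij}^2$ and $R_{S,T}$ is.

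Give $R_{ij}$ the multidegree $\mathbf e_i-\mathbf e_j$, where the $\mathbf e_i$ are the standard unit vectors. The generators have distinct multidegrees. So it suffices to see that no product of two or more generators has the same multidegree and the same $s$ as a generator. For $b_{ij}$, such a product would be some $h_ah_b$, which forces $j=i+1$.

For $h_{S,T}$, note that $s$ equals the sum of the positive coordinates of the multidegree for every generator. Hence no cancellation occurs among the multidegrees of the factors. The nonzero coordinates for $h_{S,T}$ are $\pm1$, so the factors are classes $h_{S',T'}$ with $S'\subset S$ and $T'\subset T$, whose intervals partition $S\cup T$. By the condition on initial segments, there is only one factor.
\end{proof}

\section{The complexes $\Phi\nabla_\la$}

By (c), $\nabla_\la(kv_0\oplus V)$ is the space of highest weight vectors of weight $\la$ for $GL(U)$ in $\Sym(U\ox(kv_0\oplus V))$, where $U$ is a space of large dimension. Therefore the spaces
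$$
B_{\la\nu}=(\Phi\nabla_\la)^\nu
$$
span a subalgebra of the polynomial algebra $\Sym(U\ox(kv_0\oplus V))\ox\Sym(V)$. We arrange the variables in a matrix $(Z_{ab})_{a,b\ge0}$. The rows $a\ge1$ come from a basis of $U$, the columns come from $v_0,v_1,\dots$, the entries $Z_{0b}$ for $b\ge1$ generate $\Sym(V)$, and $Z_{00}=0$. The differential is the derivation given by
$$
eZ_{ab}=Z_{a0}Z_{0b}.
$$
Write $[\,\text{rows}\mid\text{columns}\,]$ for a minor of this matrix, and put, for $i\ge1$,
$$
\begin{array}{ll}
p_i=[1,\dots,i\mid 1,\dots,i],\quad& x_i=[1,\dots,i\mid 0,\dots,i-1],\\[1mm]
z_i=[0,\dots,i\mid 0,\dots,i],& y_i=[0,\dots,i-1\mid 1,\dots,i].
\end{array}
$$
Then $p_i,z_i\in B_{(1^i)(1^i)}$, $x_i\in B_{(1^i)(1^{i-1})}$ and $y_i\in B_{(1^{i-1})(1^i)}$. The degree of $p_i$ is $-i$, and that of $x_i$, $y_i$ and $z_i$ is $1-i$. As in \eqref{dminor}, the differential borders a minor by the row $0$ and the column $0$, so that
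\begin{equation}\label{e}
ep_i=z_i\qquad\text{and}\qquad ex_i=ey_i=ez_i=0.
\end{equation}

\begin{lemma}\label{step}
If $(\la,\nu)$ is not admissible, then $M_\nu(\Phi\nabla_\la)=0$. If it is admissible, then $M_\nu(\Phi\nabla_\la)$ has dimension one, and is generated by the cycle
$$
\gamma_{\la\nu}=\prod_{i\ge1}x_i^{(\la_i-\nu_i)_+}\,y_i^{(\nu_i-\la_i)_+}\,p_i^{m_i(\la,\nu)},
$$
where $a_+=\max(a,0)$. The degree of $\gamma_{\la\nu}$ is congruent to $\ep(\la)+\ep(\nu)$ mod $2$.
\end{lemma}

\begin{proof}
By the branching rule and the Pieri rule for characters, $\dim B_{\la\nu}$ is the number of partitions $\kappa$ with
$$
\max(\la_{i+1},\nu_{i+1})\le\kappa_i\le\min(\la_i,\nu_i)\qquad\text{for all $i$.}
$$
Such a $\kappa$ exists if and only if $|\la'_c-\nu'_c|\le1$ for all $c$. Assume this. Then the difference of the two bounds on $\kappa_i$ is $m_i=m_i(\la,\nu)$, and so $\dim B_{\la\nu}=\prod_i(m_i+1)$.

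There are $(\la_i-\nu_i)_+$ columns $c$ with $(\la'_c,\nu'_c)=(i,i-1)$, and $(\nu_i-\la_i)_+$ columns with $(\la'_c,\nu'_c)=(i-1,i)$. Thus the elements
$$
\prod_ix_i^{(\la_i-\nu_i)_+}\,y_i^{(\nu_i-\la_i)_+}\,p_i^{a_i}z_i^{m_i-a_i}\qquad(0\le a_i\le m_i)
$$
belong to $B_{\la\nu}$. They are linearly independent, because the $p_i$ and the $z_i$ are algebraically independent. To see the latter, set $Z_{a0}=1$ and $Z_{ab}=0$ for $a,b\ge1$ with $a\ne b$. Then $p_i=Z_{11}\cdots Z_{ii}$ and $z_i/p_i=\sum_{1\le a\le i}Z_{0a}/Z_{aa}$. Hence these elements form a basis.

By \eqref{e}, the complex $B_{\la\nu}$ is, up to a shift, the tensor product over $i$ of the complexes of forms of degree $m_i$ in $p_i$ and $z_i$, with $e(p_i^az_i^b)=ap_i^{a-1}z_i^{b+1}$. The cohomology of the $i$th factor is zero if $m_i$ is odd, and has the basis $p_i^{m_i}$ if $m_i$ is even. This proves the first two assertions.

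The factors $p_i^{m_i}$ of $\gamma_{\la\nu}$ have even degree. A factor $x_i$ or $y_i$ has degree $1-i$, and the corresponding column changes $\ep$ by $\pm(i-1)$. The last assertion follows.
\end{proof}

Multiplicity spaces which are tensor products of spaces of binary forms, as above, are familiar from branching rules in characteristic zero ({\it cf.}\ \cite{wy}).

\begin{lemma}\label{mult}
The filtration of Lemma \ref{key} on $\bigoplus_\nu M_\nu(L_n)=\bigoplus_\nu M_\nu(\Phi L_{n-1})$ is multiplicative. The associated graded ring is
$$
\bigoplus_{\la,\nu}M_\la(L_{n-1})\ox H(B_{\la\nu}),
$$
with the product taken in each factor.
\end{lemma}

\begin{proof}
Put $L=L_{n-1}$. Since the order is compatible with addition, we have $L_{\le\la}L_{\le\mu}\subset L_{\le\la+\mu}$ and $L_{<\la}L_{\le\mu}\subset L_{<\la+\mu}$. A map $\nabla_\la\ox\nabla_\mu\to\nabla_{\la+\mu}$ is determined by its value on the highest weight vector. So the associated graded algebra of $L$ is $\bigoplus_\la L^\la\ox\nabla_\la$ with the product taken in each factor. Now apply $\Phi$ and take highest weight vectors. Both operations respect products and are exact on good functors. Passing to cohomology gives the lemma.
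\end{proof}

\section{The functors $\La^{r(1)}\ox\nabla_\la$}

The next lemma is a homological form of the sign rule for domino tilings. Closely related Ext groups were computed by Cha{\l}upnik \cite{ch}.

\begin{lemma}\label{twist}
The module $M_\nu(\La^{r(1)}\ox\nabla_\la)$ is concentrated in degrees congruent to $\ep(\la)+\ep(\nu)$ mod $2$.
\end{lemma}

\begin{proof}
Let $W$ be a space with basis $\xi$ and $\eta$, and put $e\xi=\eta$ and $e\eta=0$. Extend $e$ to a derivation of $\La(V\ox W)$. We grade this complex by half the number of $\eta$'s minus half the number of $\xi$'s. In polynomial degree two it is $\La^2V\to V\ox V\to\La^2V$, whose cohomology is the Frobenius twist $V^{(1)}$, spanned by the classes of $v\xi\wedge v\eta$. By the K\"unneth theorem, the whole cohomology is the exterior algebra on these classes. Hence
$$
K=\La^{2r}(-\ox W)
$$
is a complex with good terms which is quasi-isomorphic to $\La^{r(1)}$. We have to compute the cohomology of $(\nabla_\la\ox K)^\nu$.

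Put $\theta=\nu-\la$. The weight space of $K$ for $\theta$ is zero unless $|\theta|=2r$ and every $\theta_i$ is $0$, $1$ or $2$, and then it is $\bigotimes_i\La^{\theta_i}W$. We examine the conditions in (d). Let $a>\la_i-\la_{i+1}$. Since $\la$ and $\nu$ are partitions, $\la_i-\la_{i+1}\ge\max(0,\theta_{i+1}-\theta_i)$, and so
$$
\theta_i+a>\max(\theta_i,\theta_{i+1}).
$$
The target of $E_{i,i+1}^{(a)}$ is zero unless $\theta_i+a\le2$ and $a\le\theta_{i+1}$. These inequalities force $a=\theta_i=\theta_{i+1}=1$ and $\la_i=\la_{i+1}$. In that case the operator is the product $W\ox W\to\La^2W$ on the factors $i$ and $i+1$, and its kernel consists of the symmetric tensors.

Call a maximal set of consecutive indices $i$, all with $\theta_i=1$ and with the same $\la_i$, a {\it run}. We have shown that $(\nabla_\la\ox K)^\nu$ is a tensor product of complexes. There is a factor $\La^2W$ for each $i$ with $\theta_i=2$, and a divided power $\Gamma^mW$ for each run of length $m$. The factor $\La^2W$ has dimension one and degree zero. In $\Gamma^mW$ we have $e(\xi^{(a)}\eta^{(b)})=(b+1)\xi^{(a-1)}\eta^{(b+1)}$. Its cohomology is therefore zero if $m$ is odd, and has the basis $\eta^{(m)}$, of degree $m/2$, if $m$ is even.

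On the other hand, $\ep(\nu)-\ep(\la)=\sum_i(i-1)\theta_i$. Modulo $2$, an index with $\theta_i=2$ contributes zero to this sum, and a run of even length $m$ contributes $m/2$. The lemma follows.
\end{proof}

\section{The classes modulo squares}

Let $J_n\subset L_n$ be the subfunctor spanned by the squares of the nonconstant monomials. It consists of cycles of even degree. For $r\ge0$, each homogeneous natural map $\beta\colon\La^{r(1)}\to J_n$ defines, by multiplication, a chain map
$$
f_\beta\colon\La^{r(1)}\ox L_n\to L_n.
$$
Here and below we suppress shifts of even degree. The source of $f_\beta$ is even by Lemma \ref{key}. Let
$$
D_n^\nu\subset M_\nu(L_n)
$$
be the sum of the images of $M_\nu(f_\beta)$ for all $r$ and $\beta$. Only $r=0$ contributes in polynomial degree zero. So \eqref{M0} shows that
\begin{equation}\label{D0}
D_n^\emptyset\ \text{ is the ideal of $HX_n$ generated by the $b_{ij}$ for $0\le i<j\le n$.}
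\end{equation}

The Lie algebra acts trivially on a Frobenius twist, and $\La^r(kv_0\oplus V)=\La^rV\oplus\La^{r-1}V$. Therefore \eqref{Phi} gives an isomorphism of complexes
\begin{equation}\label{commute}
\Phi(\La^{r(1)}\ox F)=\big(\La^{r(1)}\oplus\La^{(r-1)(1)}\big)\ox\Phi F.
\end{equation}

\begin{lemma}\label{persist}
For each $\beta\colon\La^{r(1)}\to J_{n-1}$, the image of $M_\nu(\Phi f_\beta)$ is contained in $D_n^\nu$.
\end{lemma}

\begin{proof}
We have $J_{n-1}(kv_0\oplus V)\subset J_n(V)$. Thus the value of $\beta$ on $kv_0\oplus V$ consists of two natural maps $\beta'\colon\La^{r(1)}\to J_n$ and $\beta''\colon\La^{(r-1)(1)}\to J_n$. Under \eqref{commute}, the components of $\Phi f_\beta$ are $f_{\beta'}$ and $f_{\beta''}$.
\end{proof}

A partition is {\it restricted} if its nonempty columns have distinct lengths.

\begin{lemma}\label{nonres}
If $\nu$ is not restricted, then $D_n^\nu=M_\nu(L_n)$.
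\end{lemma}

\begin{proof}
We read the complex $X_n$ from the opposite end. For a functor $G$, consider the complex $X_n\ox G(U_n)$ with differential $d+\sum_{i<l}R_{il}\ox E_{li}$, where $E_{li}$ sends $u_i$ to $u_l$. Denote its cohomology by $H_n(G)$. By (c) and \eqref{dL},
$$
M_\nu(L_n)=H_n(\nabla_\nu).
$$
The substitution $R_{ij}\mapsto R_{n-j,n-i}$ is an automorphism of the differential algebra $X_n$. Together with the reversal of the basis of $U_n$, it identifies $X_n\ox G(U_n)$ with $(\Phi^{n+1}G)(0)$. Hence
$$
H_n(G)\cong M_\emptyset(\Phi^{n+1}G),
$$
naturally in $G$.

By assumption, $\nu=\kappa+(2^r)$ for a partition $\kappa$ and some $r\ge1$. In $\Sym(U\ox V)$, consider the squares of the $r\times r$ minors with columns $v_1,\dots,v_r$. They span a copy of $\La^{r(1)}(U)$. By (c), multiplication by them gives a map of functors of $U$,
$$
g\colon\La^{r(1)}\ox\nabla_\kappa\to\nabla_\nu.
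$$
It sends the product of the highest weight vectors to a nonzero highest weight vector. Since $M_\la(\nabla_\nu)$ is $k$ for $\la=\nu$ and is zero otherwise, all $M_\la(g)$ are onto. As $\ep(\kappa)\equiv\ep(\nu)$ mod $2$, Lemma \ref{twist} shows that the source and the target of $g$ are both even after a shift by $\ep(\nu)$. Applying Lemma \ref{key} $n+1$ times, we see that
$$
H_n(g)\colon\La^{r(1)}(U_n)\ox H_n(\nabla_\kappa)\to H_n(\nabla_\nu)
$$
is onto.

In other words, $M_\nu(L_n)$ is spanned by the products $R_{S,\{n+1,\dots,n+r\}}^2\,x$ with $S\subset\{0,\dots,n\}$ and $x\in M_\kappa(L_n)$. Let $\beta\colon\La^{r(1)}\to J_n$ be given by the squares of the minors with rows $S$ and columns in $V$. Then the product above is the image under $M_\nu(f_\beta)$ of the class of the highest weight cycle $(v_1\wedge\dots\wedge v_r)^{(1)}\ox x$.
\end{proof}

We turn to the classes which remain. Let $\bn=(\nu^0,\dots,\nu^n)$ be an admissible sequence in which $\nu^0,\dots,\nu^{n-1}$ are restricted. Each $m_i(\nu^{l-1},\nu^l)$ is then even and at most one, and hence zero. That is, the paths of $\bn$ have horizontal steps only at height zero. With the notation of \eqref{ST}, put
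$$
P(\bn)=\prod_cP_c(\bn)\in L_n(V),\qquad\text{where}\quad P_c(\bn)=R_{S_c,\,T_c\cup\{n+1,\dots,n+(\nu^n)'_c\}}.
$$
The empty minor is $1$, and so is the element $P$ of the empty sequence.

\begin{lemma}\label{lead}
The element $P(\bn)$ is a cycle and a highest weight vector of weight $\nu^n$. Its class in $M_{\nu^n}(\Phi L_{n-1})$ lies in filtration $\nu^{n-1}$ and has leading term
$$
[P(\nu^0,\dots,\nu^{n-1})]\ox\gamma_{\nu^{n-1}\nu^n}.
$$
\end{lemma}

\begin{proof}
The factor $P_c(\bn)$ is a highest weight vector whose weight is the $c$th column of $\nu^n$. By \eqref{dL}, its differential is the sum of the minors obtained by adding the row $l$ and the column $l$, for $l\le n$ outside $S_c\cup T_c$. The $c$th path has height zero at such an $l$, and so $S_c$ and $T_c$ have the same number $a$ of elements less than $l$. The first $a+1$ columns of the enlarged minor are then supported in $a$ rows, and the minor vanishes. Thus $P_c(\bn)$ is a cycle.

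By Lemma \ref{mult}, it suffices to find the leading term of each factor. Let $S'$ and $T'$ be the sets \eqref{ST} for the $c$th column of $\bn'=(\nu^0,\dots,\nu^{n-1})$, and put $r=(\nu^{n-1})'_c$. The minors with rows $S'$, whose columns consist of $T'$ and $r$ vectors of $V$, define a chain map
$$
\rho\colon\La^r\to(L_{n-1})_{\le(1^r)}
$$
which corresponds to $P_c(\bn')$ under (a). If the $c$th path goes down at $n$, then $P_c(\bn)=\Phi\rho(x_r)$. If it goes up, then $P_c(\bn)=\Phi\rho(y_{r+1})$, by expansion along the row $n$. Otherwise $r=0$ and $P_c(\bn)=\Phi\rho(1)$. The leading terms are $P_c(\bn')\ox x_r$, $P_c(\bn')\ox y_{r+1}$ and $P_c(\bn')\ox1$, respectively. Their product over $c$ is the stated one.
\end{proof}

\begin{lemma}\label{span}
Modulo $D_n^\nu$, the module $M_\nu(L_n)$ is spanned by the classes $[P(\bn)]$, where $\bn$ runs through the admissible sequences $(\nu^0,\dots,\nu^n)$ of restricted partitions with $\nu^n=\nu$.
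\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=-1$ being trivial. By Lemma \ref{nonres}, we may assume that $\nu$ is restricted. Let
$$
f\colon\bigoplus_{r,\beta}\La^{r(1)}\ox L_{n-1}\to L_{n-1}
$$
be the sum of the maps $f_\beta$. It is a map of even complexes, and $\operatorname{Im}M_\la(f)=D_{n-1}^\la$. Let $C_\la$ be the span of the $[P(\bn')]$ for the admissible sequences $\bn'=(\nu^0,\dots,\nu^{n-1})$ of restricted partitions with $\nu^{n-1}=\la$. By the inductive hypothesis, $M_\la(L_{n-1})=C_\la+D_{n-1}^\la$.

By Lemmas \ref{step} and \ref{lead}, the leading terms of the classes in the statement span the spaces $C_\la\ox M_\nu(\Phi\nabla_\la)$. Lemma \ref{key}(2) shows that these classes span $M_\nu(L_n)$ modulo the image of $M_\nu(\Phi f)$. This image lies in $D_n^\nu$ by Lemma \ref{persist}.
\end{proof}

\begin{corollary}\label{module}
As a module over $k[b_{ij}:0\le i<j\le n]$, $HX_n$ is generated by the classes $[P(\bn)]$ for the admissible sequences of restricted partitions with $\nu^n=\emptyset$. Each of these classes is a product of classes $h_{S,T}$.
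\end{corollary}

\begin{proof}
The first statement follows from Lemma \ref{span} and \eqref{D0} by induction on $s$. If $\nu^n=\emptyset$, then $P_c(\bn)=R_{S_c,T_c}$. The portions of the $c$th path which lie above height zero give Dyck pairs. The matrix is block triangular, with one diagonal block for each of these pairs.
\end{proof}

\section{On the relations and the differentials}

\begin{proof}[Proof of Theorem \ref{ring}]
Let $I\subset X_n$ be the ideal generated by the $dR_{ij}$, which are the entries of $R^2$. Then $\mathcal O_n=X_n/\sqrt I$. Every boundary lies in $I$, and so restriction defines a ring homomorphism $HX_n\to\mathcal O_n$. Its image is the stated subalgebra by Theorem \ref{main}.

Let $x$ be a cycle in $\sqrt I$, and write $x^m=\sum g_{ij}\,dR_{ij}$. Then
$$
x^{2m}=\sum g_{ij}^2(dR_{ij})^2=d\Big(\sum g_{ij}^2R_{ij}\,dR_{ij}\Big).
$$
Thus $[x]$ is nilpotent, and $[x]=0$ by Theorem \ref{red}.
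\end{proof}

In May's indexing, the differential $d_r$ raises $s$ by one and lowers $w$ by $r-1$. The parity in Theorem \ref{basis} has the following consequence.

\begin{corollary}
In the May spectral sequence at the prime two, $d_r=0$ for every odd $r\ge3$. Furthermore,
$$
\sum_{s,t,w}\dim E_2^{s,t,w}\,x^ty^w=\prod_{0\le i<j}\frac1{1+(-y)^{j-i}x^{2^j-2^i}}.
$$
\end{corollary}

\begin{proof}
The differential $d_r$ lowers $w-s$ by $r$, and $w-s$ is even on $E_2$. For the same reason, the left hand side is the Euler characteristic of $X$ with respect to the sign $(-1)^{w-s}$. By \eqref{X}, this is the right hand side.
\end{proof}

Finally, let $\mathbf B$ be the group of invertible upper triangular matrices of size $n+1$ over $k$, and let $\mathbf B_{(1)}$ be its first Frobenius kernel.

\begin{corollary}
There is a ring isomorphism $\mathcal O_n\cong H^*(\mathbf B_{(1)},k)$ which sends $R_{ij}$ to $b_{ij}$.
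\end{corollary}

\begin{proof}
The ring $H^*(\mathbf B_{(1)},k)$ is the part of $HX_n$ fixed by the Frobenius kernel of the diagonal torus. This is the part in which all coordinates of the multidegree are even. In an admissible sequence $\bn$ of restricted partitions, the first nonempty member $\nu^l$, if there is one, is $(1)$. The $l$th coordinate of the multidegree of $P(\bn)$ is then $1$. Hence, by Corollary \ref{module}, the $b_{ij}$ generate $H^*(\mathbf B_{(1)},k)$. By Theorem \ref{ring}, a polynomial $f(b_{ij})$ is zero if and only if $f(R_{ij})^2=0$ in $\mathcal O_n$, that is, if and only if $f\in\sqrt I$.
\end{proof}

\end{document}
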